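\documentclass{amsart}

\usepackage{amssymb}
\usepackage{amsmath}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lm}[thm]{Lemma}
\newtheorem{ques}[thm]{Question}
\newtheorem{defn}[thm]{Definition}

\def\C{{\mathbb C}}
\def\P{{\mathbb P}}
\def\Z{{\mathbb Z}}
\def\Q{{\mathbb Q}}
\def\Qbar{\overline{\mathbb Q}}
\def\cO{{\mathcal O}}
\def\cX{{\mathcal X}}
\def\ord{\operatorname{ord}}
\def\Hom{\operatorname{Hom}}
\def\End{\operatorname{End}}

\begin{document}

\title[Sections over surfaces]{Rational connectivity and sections of
families over surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}


\maketitle

\section{Introduction}

\subsection{Statement of results}

Graber, Harris and Starr \cite{GHS} showed that a proper family of
rationally connected varieties over a smooth complex curve has a
section. With Mazur \cite{GHMS} they proved a converse: if a proper
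family over an arbitrary base acquires a section over a very general,
sufficiently positive curve, then it contains a family of rationally
connected varieties dominating the base. The prototype for these
results is the case $r=1$ of the theorem of Tsen and Lang \cite{La}.

\begin{thm}\label{tsenlang}
Let $K$ be the function field of a variety of dimension $r$ over an
algebraically closed field. If $n\geq d^r$, then every hypersurface of
degree $d$ in $\P^n_K$ has a $K$-point.
\end{thm}

This paper concerns rationally connected families over a base of
dimension two or more. We will prove that no algorithm can tell which
of them have rational sections.

\medskip

Let us first recall what one might have hoped for. A smooth
hypersurface of degree $d$ in $\P^n$, $n\geq 2$, is rationally
connected exactly when $n\geq d$. Over a surface,
Theorem~\ref{tsenlang} supplies a rational section when $n\geq d^2$,
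and the theory of rational simple connectedness of de Jong, He and
Starr \cite{dJHS} gives a geometric counterpart to this. In the range
$d\leq n<d^2$ a rational section may or may not exist. For conics the
question is settled by computing finitely many residues. In general
local conditions do not suffice (see \cite{CTPS} and \cite{AS}), but it
is natural to look for a complete list of obstructions. Over a number
field, Colliot-Th\'el\`ene's conjecture predicts such a list for all
rationally connected varieties, and with it an algorithm.

Our main result says that over a surface the problem is undecidable,
and that it becomes so within a constant of the Tsen--Lang bound.

\begin{thm}\label{mainth}
There is a constant $c$ with the following property. Fix an even
integer $d>0$, an integer $n$ with
$$
c\;\leq\; n\;\leq\; d^2-c,
$$
and an integer $a$ which is sufficiently large in terms of $d$. Then
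there is no algorithm which, given a smooth hypersurface
$X\subset\P^2\times\P^n$ of bidegree $(a,d)$ with coefficients in
$\Qbar$, decides whether the projection $X\to\P^2$ has a rational
section over $\C$.
\end{thm}

Taking $d$ large and $n\geq d$ gives families of Fano hypersurfaces.
The integers $a$, $d$ and $n$ are not part of the input, so all the
varieties in question lie in one linear system. We will see in
Section~\ref{local} that for $n\geq d+2$ the problem stays undecidable
under two further promises: that the family has a section over the
henselization of $\P^2$ at every nongeneric point, and that its generic
fiber has a zero-cycle of degree one.

\medskip

The geometric reason for Theorem~\ref{mainth} is that, once the base
has dimension two, the section problem for any projective family can be
reproduced in a rationally connected one.

\begin{thm}\label{universalth}
Let $B$ be a smooth projective complex variety of dimension $r\geq 2$,
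and let $Y\to B$ be any projective morphism. Then there is a smooth
hypersurface $X\subset B\times\P^n$, flat over $B$, whose general fiber
is a smooth Fano hypersurface, and such that $X\to B$ has a rational
section if and only if $Y\to B$ has one.

More precisely, there is a constant $c_Y$ such that the fibers may be
taken to have any even degree $d$ in any $\P^n$ with
$\max(d,c_Y)\leq n\leq d^r-c_Y$.
\end{thm}

In Section~\ref{conics} we prove analogues of both theorems for
families whose geometric generic fiber is a rational variety.

\medskip

Theorem~\ref{mainth} also has consequences that make no mention of
algorithms. Say that a rational section of $X\to\P^2$ has
\textbf{degree} at most $\delta$ if it is given by $n+1$ ternary forms
of degree $\delta$. When $n\geq d^2$, Lang's proof of
Theorem~\ref{tsenlang} produces a section whose degree is bounded in
terms of $a$, $d$ and $n$. In contrast we have the

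\begin{cor}\label{degreecor}
Let $a$, $d$ and $n$ be as in Theorem~\ref{mainth}. Among the smooth
hypersurfaces of bidegree $(a,d)$ in $\P^2\times\P^n$ which have a
rational section, the least degree of such a section is unbounded. For
those defined over $\Qbar$, it is not bounded by any computable
function of the coefficients.
\end{cor}

The closest earlier result is the theorem of Kim and Roush \cite{KR}
that Hilbert's tenth problem over $\C(t_1,t_2)$ is unsolvable. It was
extended to other function fields, including some of positive
characteristic, by Eisentr\"ager \cite{E1}, \cite{E2}. The varieties
used there are affine and are built from powers of elliptic curves; the
arguments do not address smooth projective or rationally connected
varieties. Our Lemma~\ref{coniclm}, and its use to encode
multiplication, are a version of the idea of Kim and Roush. Over number
fields, Poonen \cite{P} reduced the existence of rational points on
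arbitrary varieties to the smooth projective case, by a different
method. We also use two classical devices: substituting equations into
a form with no nontrivial zero, as in \cite{La}, and ruling out a
subvariety by specializing, as in \cite{Ko} and \cite{GHMS}. The idea
of specializing to characteristic $p$ so as to obtain examples over
$\Qbar$ appears in \cite{T}.

\medskip

The proof runs as follows. Over a surface there are forms of degree $d$
in $d^2$ variables with no nontrivial zero. Substituting the equations
of $Y$ for a few of the variables gives a very singular hypersurface
with the same rational points as $Y$, and enough variables are left
over to keep it in the Fano range. We then deform it to a smooth
hypersurface which still contains $Y$. Points of $Y$ give points of the
deformation, and points of the deformation specialize to points of $Y$.
To stay over $\Qbar$ we take the prime $5$ as deformation parameter. We
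therefore need a bounded family of projective varieties $Y$ which
encodes one and the same undecidable problem in characteristics $0$ and
$5$. We obtain it from the curves isogenous to $y^2=x^3-x$.

\section{Specialization, diagonal forms and smoothing}

A rational section of a morphism $X\to B$ is the same as a point of the
generic fiber over the function field of $B$, and we use the two
interchangeably. A \emph{zero} of a collection of forms will always
mean a nontrivial common zero.

Fix once and for all a valuation ring $\cO\subset\Qbar$ lying over $5$.
Its residue field $\kappa$ is an algebraic closure of $\mathbb F_5$. We
write $t$ for a tuple $(t_1,\dots,t_r)$. We need two versions of the
fact that rational sections persist under specialization.

\begin{lm}\label{specializationlm}
\
\begin{enumerate}
\item Let $\cX$ be a projective scheme over $\cO[t]$. If $\cX$ has a
point over $\C(t)$, then it has a point over $\kappa(t)$.
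\item Let $k\subset\C$ be algebraically closed, let $B$ be a variety
over $k$, and let $\tau\in\C$ be transcendental over $k$. Let $\cX$ be
a projective scheme over $k(B)[\tau]$. If $\cX$ has a point over
$\C(B)$, then its fiber at $\tau=0$ has a point over $k(B)$.
\end{enumerate}
\end{lm}

\begin{proof}
(1) A point over $\C(t)$ is given by a nonzero tuple of polynomials.
The requirement that the tuple lie on $\cX$ is a system of equations
over $\Qbar$ in its coefficients. By the Nullstellensatz we may take
the coefficients in $\Qbar$. Divide them by one of least valuation, and
reduce modulo the maximal ideal of $\cO$.

(2) The same argument, with the coordinate ring of an affine open
subset of $B$ in place of the polynomial ring, gives a point over
$\overline{k(\tau)}(B)$. This point is defined over $k(T\times B)$,
where $T$ is a smooth projective curve over $k$ on which $\tau$ is a
nonconstant function. Let $p\in T$ be a zero of $\tau$. The local ring
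of $T\times B$ at the generic point of $\{p\}\times B$ is a discrete
valuation ring containing $k(B)[\tau]$, with residue field $k(B)$. Now
apply the valuative criterion of properness.
\end{proof}

\begin{defn}
A \textbf{field with coordinates} $t_1,\dots,t_r$ is a field $K$
containing these elements, together with a valuation
$\ord:K^*\to\Z^r$ such that $\ord t_1,\dots,\ord t_r$ is the standard
basis. Here $\Z^r$ is ordered lexicographically.
\end{defn}

The example to keep in mind is the function field of a variety, in any
characteristic, with local parameters $t_1,\dots,t_r$ at a smooth
rational point. The value of a function regular at the point is the
least exponent occurring in its Taylor series.

\begin{lm}\label{diagonallm}
Let $d=2e$, and let $\rho$ and $\nu$ be positive integers with
$2^r\rho+\nu\leq d^r$. There are exponents
$\beta_1,\dots,\beta_\rho,\gamma_1,\dots,\gamma_\nu$ in
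$\{0,\dots,d-1\}^r$ such that the equation
$$
\sum_{i=1}^{\rho}t^{\beta_i}y_i^{e}+\sum_{j=1}^{\nu}t^{\gamma_j}z_j^{d}=0
$$
has only the trivial solution in every field with coordinates
$t_1,\dots,t_r$.
\end{lm}

\begin{proof}
Since $\rho\leq e^r$, we can choose the $\beta_i$ distinct modulo $e$.
Exactly $2^r\rho$ vectors in $\{0,\dots,d-1\}^r$ are congruent modulo
$e$ to some $\beta_i$. Choose the $\gamma_j$ to be distinct vectors
among the rest. If they are nonzero, the term $t^{\beta_i}y_i^e$ has
value congruent to $\beta_i$ modulo $e$, and the term
$t^{\gamma_j}z_j^d$ has value congruent to $\gamma_j$ modulo $d$. So
the nonzero terms of the sum have pairwise distinct values, and they
cannot cancel.
\end{proof}

Now let $q_1,\dots,q_\rho$ be quadratic forms in $x_0,\dots,x_m$. Put
$n=m+\nu$, and define a form of degree $d$ on $\P^n$ by
\begin{equation}\label{F0}
F_0(x,z)\;=\;\sum_{i=1}^{\rho}t^{\beta_i}q_i(x)^{e}
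+\sum_{j=1}^{\nu}t^{\gamma_j}z_j^{d}.
\end{equation}
By Lemma~\ref{diagonallm}, \emph{the zeros of $F_0$ over a field with
coordinates $t_1,\dots,t_r$ are exactly the vectors $(x,0)$ with $x$ a
zero of $q_1,\dots,q_\rho$}. The next lemma smooths this hypersurface
without changing its intersection with $z=0$.

\begin{lm}\label{smoothinglm}
Let $B$ be a smooth projective variety of dimension $r$ over an
algebraically closed field of characteristic zero, and let $M$ be a
very ample line bundle on $B$. Give $\P^n$ the coordinates
$x_0,\dots,x_m,z_1,\dots,z_\nu$, and suppose that $\nu>m+r$. Let $F_0$
be a section of $M\boxtimes\cO_{\P^n}(d)$ with no terms of degree one
in $z$. Then for general sections $h_1,\dots,h_\nu$ of
$M\boxtimes\cO_{\P^n}(d-1)$, the hypersurface
$$
X=\Big\{F_0+\sum_j z_jh_j=0\Big\}\;\subset\; B\times\P^n
$$
is smooth, is flat over $B$, and has smooth general fiber.
\end{lm}

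\begin{proof}
Let $\Lambda\cong B\times\P^m$ be the locus $z=0$. The linear system
spanned by $F_0$ and all the products $z_jh$ has no base points outside
$\Lambda$. So $X$ is smooth outside $\Lambda$ by Bertini's theorem.

Along $\Lambda$, the derivative of the equation of $X$ with respect to
$z_j$ is $h_j$. Since $\nu>\dim\Lambda$, general sections
$h_1,\dots,h_\nu$ have no common zero on $\Lambda$. Thus $X$ is smooth
along $\Lambda$. It follows also that its equation does not vanish
identically on any fiber of $B\times\P^n\to B$, so that $X$ is flat
over $B$. The last assertion is generic smoothness.
\end{proof}

\section{Proof of main theorem}\label{mainsec}

Throughout this section $r=2$, and $k$ denotes either $\Qbar$ or
$\kappa$. Most of the work is in constructing the quadrics to be
substituted in \eqref{F0}.

For $\lambda\in k\setminus\{0,1\}$ let $E_\lambda\subset\P^2$ be the
Legendre curve
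$$
\eta^2\zeta=\xi(\xi-\zeta)(\xi-\lambda\zeta),
$$
with origin $[0:1:0]$. The function $y=\eta/\zeta$ has a simple zero at
each point of order two. Recall that if $L$ is the function field of an
abelian variety $A$ over $k$, then an element of $E_\lambda(L)$ is a
morphism $A\to E_\lambda$, and so is a homomorphism plus a constant.

\begin{defn}
Let $Q=[\xi:\eta:\zeta]$ and $Q'=[\xi':\eta':\zeta']$ be $L$-points of
two Legendre curves. We write $Q\succ Q'$ if the form
\begin{equation}\label{conic}
\eta\zeta'\,u^2+\eta'\zeta\,v^2-\zeta\zeta'\,w^2
\end{equation}
has a zero $(u,v,w)$ over $L$.
\end{defn}

This does not depend on the choice of homogeneous coordinates for $Q$
and $Q'$. The form is allowed to be degenerate.

\begin{lm}\label{coniclm}
Let $C_1$, $C_2$ and $C_3$ be Legendre curves over $k$, and let
$L=k(C_1\times C_2)$. Let $Q\in C_1(L)$ be the first projection, and
let $Q'\in C_3(L)$ be arbitrary. Then $Q\succ Q'$ if and only if the
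morphism $Q'$ factors through $Q$.
\end{lm}

\begin{proof}
If $Q'$ factors through $Q$, we can take the coefficients of
\eqref{conic} in $k(C_1)$. Theorem~\ref{tsenlang} then gives a zero.

Otherwise $Q'(p_1,p_2)=f(p_1)+g(p_2)$, where $f:C_1\to C_3$ is a
morphism and $g:C_2\to C_3$ is an isogeny. The form \eqref{conic} is
then proportional to
$$
y(Q)u^2+y(Q')v^2-w^2 .
$$
Let $p\in C_1$ be a point of order two, and consider the discrete
valuation of $L$ along $\{p\}\times C_2$. The function $y(Q)$ is a
uniformizer. The function $y(Q')$ is a unit, with residue
$p_2\mapsto y\big(f(p)+g(p_2)\big)$. This residue has zeros, and the
order of each is the inseparable degree of $g$, which is odd. So it is
not a square in $k(C_2)$. Therefore $w^2-y(Q')v^2$ is nonzero and of
even valuation whenever $(v,w)\neq(0,0)$, while $y(Q)u^2$ is zero or of
odd valuation. Hence the form has no zero.
\end{proof}

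Let $E=E_{-1}$ be the curve $y^2=x^3-x$. Over $\Qbar$ its endomorphism
ring is $\Z[\sqrt{-1}]$. The same is true over $\kappa$: since
$5\equiv1\pmod 4$ the reduction is ordinary, so its endomorphism ring
is a quadratic order containing $\Z[\sqrt{-1}]$.

\begin{lm}\label{isogenylm}
Let $\ell\equiv 3\pmod 4$ be a prime, and let $\pi:E\to E'$ be an
isogeny of degree $\ell$ over $k$. Then $\psi\phi\in\ell\,\Z[\sqrt{-1}]$
for all $\phi\in\Hom(E,E')$ and $\psi\in\Hom(E',E)$.
\end{lm}

\begin{proof}
The prime $\ell$ is inert in $\Z[\sqrt{-1}]$, so an endomorphism of $E$
whose degree is divisible by $\ell$ is itself divisible by $\ell$. This
applies to $\psi\pi$ and to $\hat\pi\phi$, where $\hat\pi$ is the dual
isogeny. Their product $\ell\,\psi\phi$ is therefore divisible by
$\ell^2$.
\end{proof}

For each prime $\ell\equiv3\pmod4$ choose $\lambda_\ell\in\Qbar$ such
that there is an isogeny $E\to E_{\lambda_\ell}$ of degree $\ell$. Such
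a number can be computed from $\ell$, using the modular polynomial
$\Phi_\ell$. The $j$-invariant
$$
256\,\frac{(\lambda_\ell^2-\lambda_\ell+1)^3}
{\lambda_\ell^2(1-\lambda_\ell)^2}
$$
is an algebraic integer, and it follows that $\lambda_\ell$ and
$1-\lambda_\ell$ are units of $\cO$. So $E_{\lambda_\ell}$ reduces to a
Legendre curve over $\kappa$, and the isogeny reduces to one of degree
$\ell$.

\medskip

We use two results from logic. By the theorem of Davis, Putnam,
Robinson and Matiyasevich \cite{M}, every recursively enumerable subset
of $\Z$ is Diophantine over $\Z$; that is, it is a projection of the
set of solutions of a finite system of polynomial equations. By a
theorem of Denef \cite{D}, the subset $\Z$ of $\Z[\sqrt{-1}]$ is
Diophantine over $\Z[\sqrt{-1}]$.

Fix a set $S$ of primes congruent to $3$ modulo $4$ which is
recursively enumerable but not recursive. By these two results there is
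a finite system $\Sigma$ of polynomial equations in unknowns
$\alpha_1,\dots,\alpha_N$ such that
$$
S=\{\alpha_1:\ (\alpha_1,\dots,\alpha_N)\in\Z[\sqrt{-1}]^N
\text{ is a solution of }\Sigma\}.
$$
We may assume that $\Sigma$ has integer coefficients. Indeed, we can
replace $\sqrt{-1}$ by a new unknown whose square is $-1$, and this is
harmless because conjugation fixes $S$. By adding more unknowns, we may
then assume that every equation has one of the forms
$$
\alpha_i=1,\qquad \alpha_i+\alpha_j=\alpha_l,\qquad
\alpha_i\alpha_j=\alpha_l .
$$
Finally, the elements of $S$ are odd. So we may add equations of the
first two forms which say that $\alpha_1\in1+2\Z[\sqrt{-1}]$. The
\emph{linear} equations of $\Sigma$ then already imply that
$\alpha_1\neq0$.

\begin{prop}\label{quadricprop}
There are quadratic forms $q_1,\dots,q_\rho$ in variables
$x_0,\dots,x_m$, with coefficients in $\Z[\lambda,t_1,t_2]$, such that
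for every prime $\ell\equiv3\pmod4$ the following hold after
substituting $\lambda=\lambda_\ell$.
\begin{enumerate}
\item If $\ell\in S$, the forms have a zero over $\Qbar(t_1,t_2)$.
\item If $\ell\notin S$, their reductions have no zero over
$\kappa(t_1,t_2)$.
\item In either case they have zeros over $\Qbar(t_1^{1/2},t_2)$ and
over $\Qbar(t_1^{1/3},t_2)$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $E'$ be $E_{\lambda_\ell}$ if $k=\Qbar$, and its reduction if
$k=\kappa$. The function field of $E\times E'$ is
$$
L=k(t_1,t_2)(y_1,y_2),\qquad y_1^2=t_1^3-t_1,\qquad
y_2^2=t_2(t_2-1)(t_2-\lambda_\ell),
$$
and the two projections are the points $P_1=[t_1:y_1:1]\in E(L)$ and
$P_2=[t_2:y_2:1]\in E'(L)$. Consider unknown points
$$
U\in E'(L),\qquad R_1,\dots,R_N\in E(L),\qquad T_0,\dots,T_N\in E(L),
$$
subject to the following conditions.
\begin{enumerate}
\item[(a)] $P_1\succ U$, and $P_1\succ R_j$ and $P_2\succ T_j$ for all
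$j$.
\item[(b)] $P_2+U\succ R_1+T_0$.
\item[(c)] $P_1+T_0\succ R_j+T_j$ for $1\leq j\leq N$.
\item[(d)] $R_i=P_1$ for each equation $\alpha_i=1$ of $\Sigma$, and
$R_i+R_j=R_l$ for each equation $\alpha_i+\alpha_j=\alpha_l$.
\item[(e)] $P_1+T_j\succ R_i+T_l$ for each equation
$\alpha_i\alpha_j=\alpha_l$ of $\Sigma$.
\end{enumerate}
We claim that, for either choice of $k$, these conditions can be
satisfied if and only if $\ell\in S$.

\medskip

By Lemma~\ref{coniclm}, condition (a) says that up to additive
constants
$$
U=\phi P_1,\qquad R_j=\alpha_jP_1,\qquad T_j=\psi_jP_2,
$$
for some $\phi\in\Hom(E,E')$, $\alpha_j\in\End(E)=\Z[\sqrt{-1}]$ and
$\psi_j\in\Hom(E',E)$. Assume this. The pair $(P_1+T_j,P_2)$ is then an
automorphism of the variety $E\times E'$, so we may apply
Lemma~\ref{coniclm} with $Q=P_1+T_j$. Up to a constant,
$$
R_i+T_l=\alpha_i(P_1+T_j)+(\psi_l-\alpha_i\psi_j)P_2 .
$$
Thus (e) says that $\psi_l=\alpha_i\psi_j$. In the same way (c) says
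that $\psi_j=\alpha_j\psi_0$. Exchanging the roles of the two factors,
we see that (b) says that $\alpha_1=\psi_0\phi$.

Suppose all the conditions hold. By (d), the $\alpha_j$ satisfy the
linear equations of $\Sigma$. Hence $\alpha_1\neq0$, and so $\psi_0$ is
nonzero and therefore surjective. For each multiplicative equation of
$\Sigma$, conditions (c) and (e) give
$(\alpha_l-\alpha_i\alpha_j)\psi_0=0$, so that
$\alpha_l=\alpha_i\alpha_j$. Thus the $\alpha_j$ solve $\Sigma$, and
$\alpha_1$ is a prime belonging to $S$. By Lemma~\ref{isogenylm},
$\alpha_1=\psi_0\phi$ is divisible by $\ell$. So $\ell=\alpha_1\in S$.

Conversely, if $\ell\in S$, choose a solution of $\Sigma$ with
$\alpha_1=\ell$. Let $\phi$ be an isogeny of degree $\ell$, let
$\psi_0$ be its dual, put $\psi_j=\alpha_j\psi_0$, and take all the
additive constants to be zero. Then (a)--(e) hold. This proves the
claim.

\medskip

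It remains to express the conditions by quadrics which depend neither
on $\ell$ nor on $k$. Introduce a further unknown point for each sum
that occurs in (a)--(e), and an unknown point $[u:v:w]$ for each
occurrence of $\succ$. Every unknown is now a point of $\P^2(L)$. The
graph of addition on the Legendre curve over
$\Z[\lambda,1/(2\lambda(1-\lambda))]$ is closed in $(\P^2)^3$, so it is
cut out by finitely many trihomogeneous polynomials with coefficients
in $\Z[\lambda]$. The form \eqref{conic} is also trihomogeneous. So our
conditions amount to a fixed finite system of multihomogeneous
equations in a finite number $s$ of nonzero vectors of $L^3$, with
coefficients in $\Z[\lambda,t_1,t_2,y_1,y_2]$.

Expand the unknowns and the equations in the basis $1,y_1,y_2,y_1y_2$
of $L$ over $k(t_1,t_2)$. This produces a closed subscheme $W$ of
$(\P^{11})^s$ over $\Z[\lambda,t_1,t_2]$. After the substitution
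$\lambda=\lambda_\ell$, the scheme $W$ has a point over $k(t_1,t_2)$ if
and only if $\ell\in S$.

Let $Y$ be the disjoint union of $W$ and the subschemes of $\P^1$
defined by $u^2=t_1v^2$ and $u^3=t_1v^3$. The latter two have no points
over $\kappa(t_1,t_2)$, and they supply the points required in (3).
Embed $Y$ in a projective space over $\Z[\lambda,t_1,t_2]$. After a
Veronese embedding of sufficiently high degree it is cut out by
finitely many quadrics, and these are the $q_i$.
\end{proof}

We can now prove the main theorem.

\begin{proof}[Proof of Theorem~\ref{mainth}]
With $m$ and $\rho$ as in Proposition~\ref{quadricprop}, put
$$
c=\max(2m+3,\,4\rho).
$$
Given $d$ and $n$ as in the theorem, let $\nu=n-m$. Then $\nu>m+2$ and
$4\rho+\nu\leq d^2$. So \eqref{F0} defines a form $F_0$ with
coefficients in $\Z[\lambda,t_1,t_2]$. Its total degree in $t_1,t_2$ is
bounded in terms of $d$. Let $a$ be any positive integer at least this
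large, and homogenize $F_0$ to a form of bidegree $(a,d)$ on
$\P^2\times\P^n$.

Given a prime $\ell\equiv3\pmod4$, compute $\lambda_\ell$ and
substitute it for $\lambda$. Then search for forms $h_1,\dots,h_\nu$ of
bidegree $(a,d-1)$ with integer coefficients such that
\begin{equation}\label{Xl}
X_\ell=\Big\{F_0+5\sum_jz_jh_j=0\Big\}\;\subset\;\P^2\times\P^n
\end{equation}
is smooth over $\Qbar$ and flat over $\P^2$. Both conditions can be
tested by elimination theory. The search terminates, by
Lemma~\ref{smoothinglm}, because the tuples with coefficients in $5\Z$
are Zariski dense in the space of all tuples.

If $\ell\in S$, the $q_i$ have a zero $x$ over $\Qbar(t_1,t_2)$, and
$(x,0)$ is a rational section of $X_\ell\to\P^2$. Conversely, suppose
that $X_\ell\to\P^2$ has a rational section over $\C$. The equation of
its generic fiber has coefficients in $\cO[t_1,t_2]$, and has the same
reduction as $F_0$. By Lemma~\ref{specializationlm}(1), the reduction
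of $F_0$ has a zero over $\kappa(t_1,t_2)$. By Lemma~\ref{diagonallm},
so do the reductions of the $q_i$. Proposition~\ref{quadricprop} now
gives $\ell\in S$.

Thus $X_\ell$ can be computed from $\ell$, and it has a rational
section exactly when $\ell\in S$. An algorithm as in the theorem would
make $S$ recursive.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{degreecor}]
For given $X$ and $\delta$, a rational section of degree at most
$\delta$ is a nonzero solution of an explicit system of homogeneous
equations in finitely many complex unknowns. If $X$ is defined over
$\Qbar$, elimination theory decides whether one exists. A computable
bound for $\delta$, and in particular a constant one, would therefore
contradict Theorem~\ref{mainth}.
\end{proof}

\section{The general case}

We turn to an arbitrary base and an arbitrary family. The construction
is the same, with a transcendental number in place of the prime $5$.

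\begin{proof}[Proof of Theorem~\ref{universalth}]
Choose a countable algebraically closed field $k\subset\C$ over which
$B$ and $Y$ are defined, and local parameters $t_1,\dots,t_r$ at a
$k$-point of $B$. Embed the generic fiber of $Y$ in some $\P^m_{k(B)}$
so that it is cut out by quadrics $q_1,\dots,q_\rho$, and put
$$
c_Y=\max(2m+r+1,\,2^r\rho).
$$
Since $r\geq2$, for all large even $d$ there are integers $n$ with
$\max(d,c_Y)\leq n\leq d^r-c_Y$. For any such pair, $\nu=n-m$ satisfies
$\nu>m+r$ and $2^r\rho+\nu\leq d^r$.

Define $F_0$ by \eqref{F0}. After clearing denominators, we may regard
it as a section of $M\boxtimes\cO_{\P^n}(d)$ for some very ample $M$.
Choose $h_1,\dots,h_\nu$ over $k$ as in Lemma~\ref{smoothinglm}, choose
$\tau\in\C$ transcendental over $k$, and let
$$
X=\Big\{F_0+\tau\sum_jz_jh_j=0\Big\}\;\subset\;B\times\P^n .
$$
Smoothness of the total space and flatness over $B$ are open conditions
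on the parameter of this pencil. They are defined over $k$ and hold at
the value $1$, so they hold at $\tau$. The general fiber is then
smooth, and it is Fano because $n\geq d$.

The generic fiber of $X$ contains that of $Y$, so a rational section of
$Y$ gives one of $X$. Conversely, if $X$ has a rational section, then
$F_0$ has a zero over $k(B)$ by Lemma~\ref{specializationlm}(2). By
Lemma~\ref{diagonallm}, this zero is a rational section of $Y$.
\end{proof}

The construction makes sense for $r=1$ as well. But then it requires
$n<d$, so the fibers are not rationally connected, in agreement with
\cite{GHS}.

Undecidability extends to bases of higher dimension, again up to a
constant from the Tsen--Lang bound.

\begin{thm}\label{higherth}
For each $r\geq2$ there is a constant $c_r$ such that
Theorem~\ref{mainth} holds with $\P^r$ in place of $\P^2$, for even $d$
and $c_r\leq n\leq d^r-c_r$.
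\end{thm}

\begin{proof}
The forms of Proposition~\ref{quadricprop} do not involve
$t_3,\dots,t_r$. If their reductions have a zero over
$\kappa(t_1,\dots,t_r)$, then they have one over $\kappa(t_1,t_2)$:
clear denominators and give $t_3,\dots,t_r$ general values in $\kappa$.
The proof of Theorem~\ref{mainth} now applies with
$c_r=\max(2m+r+1,2^r\rho)$.
\end{proof}

\section{Application: local sections and multisections}\label{local}

The singular hypersurface $F_0=0$ has few rational points for a local
reason. We show here that no trace of this reason survives in the
smoothing.

\begin{prop}\label{localprop}
Let $B$ be a smooth complex variety of dimension $r$, and let
$X\subset B\times\P^n$ be a smooth hypersurface, flat over $B$, with
fibers of degree $d$. Suppose that $n\geq d^{r-1}+r$. Then for every
scheme-theoretic point $b\in B$ other than the generic point, $X\to B$
has a section over the henselization of $B$ at $b$.
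\end{prop}

\begin{proof}
Near $b$, write the equation of $X$ as a form $F$ whose coefficients
are regular functions, and choose \'etale coordinates $s_1,\dots,s_r$
on $B$. Since $X$ is smooth, the $r$ forms $\partial F/\partial s_i$
have no common zero on the singular locus of the fiber $X_b$. This
locus therefore has dimension at most $r-1$. The residue field $\C(b)$
is infinite, so some linear subspace $\P^{n-r}$ defined over $\C(b)$
misses it.

The field $\C(b)$ has transcendence degree at most $r-1$, and
$n-r\geq d^{r-1}$. By Theorem~\ref{tsenlang}, $X_b\cap\P^{n-r}$ has a
$\C(b)$-point. This is a smooth point of $X_b$, so it lifts by Hensel's
lemma.
\end{proof}

When $B$ is projective, it follows that the generic fiber has a point
over the henselization of $\C(B)$ at every nontrivial valuation which
is trivial on $\C$. We will say in this case that the family is
\textbf{locally solvable}.

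\begin{cor}\label{hassecor}
Over every smooth projective complex variety $B$ of dimension at least
two there is a locally solvable family of Fano hypersurfaces, with
smooth total space, whose generic fiber has a zero-cycle of degree one
but no rational point.
\end{cor}

\begin{proof}
Let $t_1$ be a local parameter on $B$. Let $Y$ be the disjoint union of
the normalizations of $B$ in the fields obtained by adjoining
$t_1^{1/2}$ and $t_1^{1/3}$. Apply Theorem~\ref{universalth} with $d$
large and $n\geq d^{r-1}+r$. By construction the generic fiber of $X$
contains that of $Y$, so it has points of degrees $2$ and $3$. It has
no rational point because $Y$ has none. The family is locally solvable
by Proposition~\ref{localprop}.
\end{proof}

One could try to account for these examples by a further obstruction.
The next statement shows that no effective list of obstructions will
ever be complete.

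\begin{cor}\label{obstructioncor}
Let $a$, $d$ and $n$ be as in Theorem~\ref{mainth}, with $n\geq d+2$.
Every family $X_\ell\to\P^2$ in \eqref{Xl} is locally solvable, and its
generic fiber has a zero-cycle of degree one. Moreover, let
$\mathcal N$ be any recursively enumerable set of hypersurfaces over
$\Qbar$, none of which has a rational section. Then infinitely many of
the $X_\ell$ have no rational section and do not belong to
$\mathcal N$.
\end{cor}

\begin{proof}
The first assertion follows from Proposition~\ref{localprop} and
Proposition~\ref{quadricprop}(3). The set of primes
$\ell\equiv3\pmod4$ with $X_\ell\in\mathcal N$ is recursively
enumerable and disjoint from $S$. If the second assertion failed, we
could add finitely many hypersurfaces to $\mathcal N$ and make this set
the whole complement of $S$ among such primes. Then $S$ would be
recursive.
\end{proof}

For instance, if ZFC is consistent, we may take for $\mathcal N$ the
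set of hypersurfaces for which ZFC proves that there is no rational
section.

\section{Application: families of rational varieties}\label{conics}

One might suspect that the trouble comes from the distance between
rationally connected and rational varieties. It does not. Let
$K=\C(B)$, where $B$ has dimension at least two, and let
$t_1,\dots,t_r$ be local parameters on $B$. For a nonzero form
$P\in K[x_0,\dots,x_m]$ of even degree, let $Z_P$ be the conic bundle
$$
u^2-t_1v^2=P(x)\,w^2
$$
over $\P^m_K$, and let $\tilde Z_P$ be a projective resolution which is
an isomorphism over the smooth locus. Over $K(\sqrt{t_1})$ the equation
becomes $u'v'=P(x)w^2$, so that $\tilde Z_P$ becomes a rational
variety.

\begin{thm}\label{conicth}
\
\begin{enumerate}
\item For every projective scheme $Y$ over $K$ there is a form $P$ such
that $\tilde Z_P(K)\neq\emptyset$ if and only if $Y(K)\neq\emptyset$.
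\item Let $K=\C(t_1,t_2)$. There is no algorithm which, given a form
$P$ with coefficients in $\Qbar[t_1,t_2]$, decides whether
$\tilde Z_P(K)\neq\emptyset$. This remains so when $m$ and the degrees
of $P$ in $x$ and $t$ are bounded by a suitable constant.
\end{enumerate}
\end{thm}

\begin{proof}
In case (1), take $k$, $\tau$ and the quadrics $q_1,\dots,q_\rho$ as in
the proof of Theorem~\ref{universalth}, with $k$ large enough that the
$t_i$ and the chosen point of $B$ are defined over it. In case (2),
take $\tau=5$ and the quadrics of Proposition~\ref{quadricprop} with
$\lambda=\lambda_\ell$. Choose an even integer $e>\max(m,\rho)$, and
put
$$
A=\sum_{i=1}^{\rho}t_1^{\,i}q_i(x)^e,\qquad
G=\sum_{j=0}^{m}t_1^{\,j}x_j^e,\qquad
P=t_2A+\tau^2G^2 .
$$
Evaluate these at a nonzero vector $x$ over a field with coordinates
$t_1,\dots,t_r$. In each of $A$, $G$ and $u^2-t_1v^2$, the nonzero
terms have distinct values. Consequently:
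\begin{itemize}
\item $G(x)\neq0$;
\item $A(x)=0$ only if all the $q_i(x)$ vanish, and $u^2-t_1v^2=0$ only
if $u=v=0$;
\item the second coordinate of the value of $A(x)$, and of
$u^2-t_1v^2$, is even whenever these are nonzero.
\end{itemize}
In particular $P$ is not the zero form, since the values of $t_2A(x)$
and $\tau^2G(x)^2$ differ for every nonzero $x$ over $K$.

If $x$ is a zero of the $q_i$ over $K$, then
$[u:v:w]=[\tau G(x):0:1]$ is a point of $Z_P$ above $x$. It is a smooth
point because $u\neq0$, so it lifts to $\tilde Z_P$.

Conversely, a $K$-point of $\tilde Z_P$ gives one of $Z_P$. By
Lemma~\ref{specializationlm}, the equation
$$
u^2-t_1v^2=t_2A(x)w^2
$$
then has a solution with $x\neq0$ and $(u,v,w)\neq0$, over $k(B)$ in
case (1) and over $\kappa(t_1,t_2)$ in case (2). The parity of the
second coordinate of the value forces both sides to vanish. So $u=v=0$,
$w\neq0$, and $x$ is a zero of the $q_i$. This proves (1). In case (2)
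it shows that $\tilde Z_P(K)\neq\emptyset$ exactly when $\ell\in S$.
\end{proof}

\section{Further questions}

\subsection{The last few dimensions}

Theorem~\ref{mainth} leaves a gap of bounded width below the Tsen--Lang
range. Our construction cannot close it. Each quadric in \eqref{F0}
uses up four of the $d^2$ available classes of values, and quadrics
which fail to have a zero must satisfy $4\rho\geq m+1$, usually with
much room to spare. We have made no attempt to estimate $c$.

\begin{ques}
For large $d$, is the existence of a rational section undecidable for
families of hypersurfaces of degree $d$ in $\P^{d^2-1}$ over $\P^2$?
\end{ques}

We also do not know how close to $d^2$ one can come when $d$ is a large
prime. At the other extreme, our method says nothing about fibers of
small dimension.

\begin{ques}
Is there an algorithm which decides whether a smooth cubic surface over
$\Qbar(t_1,t_2)$ has a rational point?
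\end{ques}

\subsection{Coefficients in $\Q$}

In the proof of Theorem~\ref{mainth} the bidegree is fixed, and the
input is carried by the algebraic number $\lambda_\ell$, whose degree
over $\Q$ grows with $\ell$.

\begin{ques}
Does Theorem~\ref{mainth} remain true, with the bidegree still fixed,
for hypersurfaces with coefficients in $\Q$?
\end{ques}

\subsection{Families over curves}

We have not settled whether one can decide if an arbitrary projective
family over a curve has a section. Isogenies are represented by
rational points over $\C(t)$ just as they are here, but it is not known
whether their composition can be defined there; see \cite{DF}. In
Section~\ref{mainsec} composition is detected by the conics
\eqref{conic}. Over a curve these conics always have points, and by
\cite{GHS} so does any rationally connected variety that one might put
in their place.

\end{document}
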